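\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Subfactors with prescribed outer automorphism groups]{Classification of group actions on AFD subfactors with prescribed outer automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that every second countable locally compact group is the outer automorphism group of an irreducible inclusion of AFD (approximately finite dimensional) factors of type $\mathrm{II}_1$, whose index can be any sufficiently large real number.
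In particular, there is such an inclusion all of whose automorphisms are inner.
As an application, we classify all actions of second countable locally compact groups, amenable or not, on these inclusions, up to cocycle conjugacy and up to stable conjugacy.
\end{abstract}

\maketitle

\section{Introduction}
The purpose of this paper is to construct inclusions of AFD factors of type $\mathrm{II}_1$ with finite index and prescribed outer automorphism group (Theorem \ref{main}), and to classify all group actions on them (Theorem \ref{classify}).

For the AFD factor $R$ of type $\mathrm{II}_1$, the classification of group actions goes back to Connes \cite{C}, Jones \cite{J}, Ocneanu \cite{O} and Jones--Takesaki \cite{JT}, and flows with full Connes spectrum have recently been classified by Houdayer--Marrakchi \cite{HM}.
For subfactors, actions of discrete amenable groups were treated by Loi \cite{L}, Popa \cite{P2} and Masuda \cite{M}, and actions of compact abelian groups, for index less than $4$, by Shimada \cite{S}.
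The classification theorems for subfactors in these papers concern inclusions which absorb $R$ tensorially, as strongly amenable AFD inclusions do (Popa \cite{P}).
Every second countable locally compact group acts outerly on such an inclusion.
So the existence of actions is not an issue there, and the problem is their uniqueness.

For a general AFD subfactor, the first question is which groups can act at all.
The two factors have huge automorphism groups, but the inclusion may be rigid.
Bisch--Nicoara--Popa \cite{BNP} used property (T) to find a continuum of AFD subfactors of index $6$ with one standard invariant and with trivial relative fundamental group.
Brothier--Vaes \cite{BV} obtained large families with prescribed relative fundamental group, and Bisch--Nicoara \cite{BN} have obtained continuous families with principal graph $A_\infty$.
As far as we know, however, no AFD subfactor of finite index without outer automorphisms was known.

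Theorem \ref{main} says that every second countable locally compact group $K$ occurs, in the strong sense that
\[ \Aut(M,N)=\Int(M,N)\rtimes K\]
as topological groups.
The index can be $3600$, with a standard invariant independent of $K$, or any real number $\lambda\geq 72000$.
At index $6$ we obtain $K\times \mathbf{Z}/6\mathbf{Z}$ as the outer automorphism group.
Theorem \ref{classify} then gives a complete invariant for the actions of an arbitrary second countable locally compact group $G$ on the inclusions of Theorem \ref{main}.
It consists of a homomorphism $G\to K$, up to conjugacy, and a class in $H^2(G,\mathbf{T})$.
These results do not give a classification of actions on all AFD subfactors.
In particular, our method says nothing about indices between $4$ and $6$, and we do not expect the bounds above to be optimal.

Theorem \ref{main} is a subfactor counterpart of the realization theorems for non-amenable single factors due to Ioana--Peterson--Popa \cite{IPP}, Falgui\`eres--Vaes \cite{FV} and Vaes \cite{V}.
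Several ideas in the proof come from earlier work.
The inclusions are built from those of Bisch--Haagerup \cite{BH}, and the use of rigid Bernoulli shifts in them is from \cite{BNP}.
The untwisting of cocycles is Popa's malleability argument \cite{P3}.
Recovering the base of a Bernoulli shift from a stabilizer is as in Popa--Vaes \cite{PV}, and the description of $K$ as a centralizer of a measure preserving action is due to Vaes \cite{V}.
We combine them by means of a group $\Gamma_1\times\Gamma_2$ generated by two finite subgroups in an asymmetric position.
The first factor removes all cocycles, and the second cuts the remaining symmetry down to $K$.

The contents of the sections are the following.
Section 2 collects notation and known results.
In Section 3, we attach a subfactor to each action of the free group $\mathbf{F}_\infty$ on $R$.
In Section 4, we determine all isomorphisms between these subfactors.
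In Section 5, we choose the action of $\mathbf{F}_\infty$ and prove Theorem \ref{main}.
Section 6 contains the classification of actions and some examples.

\section{Preliminaries}
All locally compact groups are second countable.

\subsection{Automorphisms and actions}
For an inclusion $M\supset N$ of factors of type $\mathrm{II}_1$ with separable preduals, $\Aut(M,N)$ is the Polish group of automorphisms of $M$ mapping $N$ onto itself.
Set
\[ \Int(M,N):=\{\Ad u\mid u\in\mathcal{U}(N)\},\qquad \Out(M,N):=\Aut(M,N)/\Int(M,N).\]
An action of a locally compact group $G$ is a continuous homomorphism $G\to\Aut(M,N)$.
Two actions $\alpha$, $\alpha'$ are cocycle conjugate if $\alpha'$ is conjugate in $\Aut(M,N)$ to $\Ad u_g\circ\alpha_g$ for an $\alpha$-cocycle $u$ in $N$.
They are stably conjugate if $\alpha\otimes\Ad\rho$ and $\alpha'\otimes\Ad\rho$ are conjugate as actions on $(M\supset N)\otimes B(L^2G)$, where $\rho$ is the right regular representation.
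Cocycle conjugacy implies stable conjugacy.

The dimension of an $N$-bimodule always means its dimension as a right module.
We use the following standard facts about an outer action of a finite group $H$ on a factor $P$ of type $\mathrm{II}_1$.
The basic extension of $P\supset P^H$ is $P\rtimes H$.
The $P^H$-bimodule $L^2(P)$ is the sum, over the irreducible representations $\pi$ of $H$, of $\dim\pi$ copies of an irreducible bimodule of dimension $\dim\pi$.
Every character of $H$ has a unitary eigenvector in $P$.
Every automorphism of $P$ fixing $P^H$ pointwise belongs to $H$.

\subsection{Infinite tensor products}
Let $B$ be a von Neumann algebra with a faithful normal tracial state, $I$ a countable set and $P:=B^{\otimes I}$.
Let $\pi_i:B\to P$ be the $i$-th embedding.
For $J\subset I$, let $P_J$ be the algebra generated by $\pi_i(B)$, $i\in J$.

\begin{lemm}
\label{mixing}
Suppose that a group acts on $I$, and acts on $P$ by trace preserving automorphisms $\sigma_g$ with $\sigma_g(\pi_i(B))=\pi_{gi}(B)$.
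Let $J$ be the union of the finite orbits in $I$.
Then every finite dimensional invariant subspace of $L^2(P)$ lies in $L^2(P_J)$.
\end{lemm}
\begin{proof}
We have $L^2(P)=\bigoplus_S (L^2(B)\ominus\mathbf{C})^{\otimes S}$, where $S$ runs over the finite subsets of $I$.
Let $\{\xi_k\}$ be an orthonormal basis of the subspace.
The function $S\mapsto\sum_k\|(\xi_k)_S\|^2$ is summable and invariant.
So it vanishes unless $S\subset J$.
\end{proof}

\subsection{Hyperbolic groups}
We call a group \emph{admissible} if it is a non-elementary hyperbolic group without non-trivial finite normal subgroups.
A subgroup of it is \emph{suitable} if it is non-elementary and normalizes no non-trivial finite subgroup.
We need the following results.

\begin{theo}
\label{hyp}
Let $G$ be an admissible group.

\textup{(1) (Ol'shanskii \cite[Theorem 2]{Ol})} Let $S_1,\dots,S_m$ be suitable subgroups and let $\Omega\subset G$ be finite.
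Then there is a homomorphism of $G$ onto an admissible group which is surjective on each $S_j$ and injective on $\Omega$.

\textup{(2) (See \cite[Theorem 6.14 and Proposition 4.33]{DGO})} For each $n\geq1$, the group $G$ has a malnormal free subgroup of rank $n$.
\end{theo}

A non-elementary torsion-free malnormal subgroup $S$ is suitable.
Indeed, an element of a finite subgroup normalized by $S$ centralizes a subgroup of finite index of $S$, and hence lies in $S$.
A non-trivial normal subgroup $S$ of an admissible group is also suitable.
It is infinite, hence non-elementary.
Thus there is a largest finite subgroup normalized by $S$ (\cite[Proposition 1]{Ol}), and this subgroup is normal in $G$.

\section{Construction of the subfactors}
In this section and the next, $H$ and $L$ are finite groups with $|H|\geq2$ and $|L|\geq3$.

\subsection{The group}
Set $F:=H*L$.
We regard $\Delta:=\Aut(H)\times\Aut(L)$ as a subgroup of $\Aut(F)$.

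\begin{prop}
\label{group}
There are admissible groups $\Gamma_1$, $\Gamma_2$, a surjective homomorphism $q:F\to\Gamma:=\Gamma_1\times\Gamma_2$ and an element $w\in\ker q$ with the following properties.

\textup{(1)} The group $\Gamma_1$ has property \textup{(T)}.

\textup{(2)} The groups $H$ and $L$ embed in both $\Gamma_1$ and $\Gamma_2$, and $H\cap lHl^{-1}=\{e\}$ in $\Gamma$ for $l\in L\setminus\{e\}$.
In particular, $H\cap L=\{e\}$.

\textup{(3)} We have $q(\delta(w))\neq e$ for every $\delta\in\Delta\setminus\{\id\}$.
\end{prop}
\begin{proof}
Lengths in $F$ are counted in syllables.
Take a reduced word $z=h_1l_1\cdots h_ml_m$ in which all non-trivial elements of $H$ and $L$ occur.
Take $h\in H\setminus\{e\}$ and distinct $l,l'\in L\setminus\{e\}$.
Set $x:=zhl$ and $y:=zhl'$, and let $r$ be their common length.
Set
\[ w:=xy^{100}xy^{101}\cdots xy^{200}.\]
Its length is $15251r$.
Call a position in a word a break if its syllable differs from the one $r$ places later.
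In the cyclic word $\delta(w)$, $\delta\in\Delta$, the distances between consecutive breaks are
\[ 100r,\ r,\ 101r,\ r,\ \dots,\ 200r,\ r,\]
and in $\delta(w)^{-1}$ they come in the reverse order.
A subword of length $1000r$ displays three consecutive distances $kr,r,k'r$, and the ordered pair $(k,k')$ determines its orientation and its position.
The subword also covers a whole block $\delta(z)^{\pm1}$, which then determines $\delta$.
Thus a word of length $1000r$ occurs at most once among all the cyclic words $\delta(w)^{\pm1}$.
In particular, the symmetrized set of $w$ satisfies $C'(1/12)$ over the free product.

Let $F_0$ be the quotient of $F$ by the normal closure of $w$.
By small cancellation theory over free products (Lyndon--Schupp \cite[Sections V.9 and V.10]{LS}), every non-trivial element of this normal closure contains more than half of a cyclic conjugate of $w^{\pm1}$.
Also, every torsion element of $F_0$ is conjugate into $H$ or $L$.
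Hence $F_0$ has a Dehn presentation, so it is hyperbolic.
The finite set $\Omega:=L\cup\bigcup_{s\in L}sHs^{-1}$ embeds in $F_0$, and $\delta(w)\neq e$ in $F_0$ for $\delta\neq\id$.

We check that $F_0$ is admissible.
A non-trivial reduced word which has no $r$-periodic subword of length $100r$ is non-trivial in $F_0$.
This applies to $U^{-1}V$ for distinct positive words $U$, $V$ in $xy$ and $xy^2$.
So $F_0$ contains a free subsemigroup of rank two and is non-elementary.
It also applies to the commutator of $s\in(H\cup L)\setminus\{e\}$ and $(xy)^n$, $n\geq1$.
So $s$ has an infinite conjugacy class in $F_0$.
Therefore $F_0$ has no non-trivial finite normal subgroup.

Let $T$ be an infinite torsion-free hyperbolic group with property (T), for example a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$.
Let $S\subset F_0$ be a malnormal free subgroup of rank two.
Then $S$ and $T$ are suitable in $F_0*T$.
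By Theorem \ref{hyp}, there is an admissible quotient $\Gamma_1$ of $F_0*T$ onto which both $S$ and $T$ are mapped, and in which the image in $F_0$ of $\Omega\cup\{\delta(w)\mid\delta\in\Delta\}$ embeds.
The group $\Gamma_1$ has property (T).
Since $S\neq F_0$, the kernel $S'$ of $F_0\to\Gamma_1$ is non-trivial, hence suitable in $F_0$.
Let $\Gamma_2$ be an admissible quotient of $F_0$ onto which $S'$ is mapped and in which $\Omega$ embeds.
Then $F_0\to\Gamma_1\times\Gamma_2$ is surjective, and (1)--(3) hold.
\end{proof}

We fix these data.
Choose a malnormal infinite cyclic subgroup $\langle a_1\rangle\subset\Gamma_1$ and a malnormal free subgroup $E=\langle a_2,b,c\rangle\subset\Gamma_2$ of rank three.
They are proper, hence of infinite index.
Identify $\mathbf{F}_\infty$ with a subgroup of $\langle b,c\rangle$, and set
\[ \Lambda:=\langle a_2\rangle*\mathbf{F}_\infty,\qquad I_1:=\Gamma_1/\langle a_1\rangle,\qquad I_2:=\Gamma_2/\Lambda,\qquad I:=I_1\times I_2.\]
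Let $o\in I$ be the base point.

\begin{lemm}
\label{sites}
\textup{(1)} Every orbit of $\langle a_1\rangle\times\langle a_2\rangle$ in $I\setminus\{o\}$ is infinite.

\textup{(2)} For a finite subset $\Sigma\subset\Gamma$, there are infinitely many $i\in I$ such that the points $gi$, $g\in\Sigma$, are distinct.
\end{lemm}
\begin{proof}
(1) By malnormality, a non-zero power of $a_1$ fixes only the base point of $I_1$.
Suppose that $g^{-1}a_2^ng\in\Lambda$ with $g\in\Gamma_2$ and $n\neq0$.
Then $g\in E=\langle a_2\rangle*\langle b,c\rangle$.
Write $g=a_2^kg'$, where $g'$ is trivial or begins with a syllable in $\langle b,c\rangle$.
The word $g'^{-1}a_2^ng'$ is reduced and belongs to $\Lambda$, so all its syllables do.
Hence $g\in\Lambda$.

(2) The sets $I_1$ and $\Gamma_2/E$ are infinite.
A non-trivial element of $\Gamma_1$ fixes at most one point of the former, and a non-trivial element of $\Gamma_2$ fixes at most one point of the latter.
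\end{proof}

\subsection{The inclusions}
Let $\beta$ be any action of $\mathbf{F}_\infty$ on $R$.
Extend it to $\Lambda$ by $\beta_{a_2}=\id$.
Choose a section $s:I_2\to\Gamma_2$ with $s(\Lambda)=e$.
Set $P:=R^{\otimes I}$, and define an action $\sigma=\sigma^\beta$ of $\Gamma$ on $P$ by
\[ \sigma_{(g_1,g_2)}(\pi_{(i,j)}(x)):=\pi_{(g_1i,g_2j)}\bigl(\beta_{s(g_2j)^{-1}g_2s(j)}(x)\bigr).\]
The restriction of $\sigma$ to $\Gamma_1$ only permutes the tensor components, and does not depend on $\beta$.
Set
\[ M_\beta:=P\rtimes_\sigma L,\qquad N_\beta:=P^H.\]
We denote the canonical unitaries of a crossed product by $u_g$.
The next lemma is stated for a slightly larger algebra than $P$, which will be needed in Section 5.

\begin{lemm}
\label{commutant}
Let $J\subset I$ be finite, let $C$ be a finite factor containing $P_J$, and set $\tilde{P}:=C\otimes P_{I\setminus J}\supset P$.

\textup{(1)} Let $D\subset\Gamma$ be a finite subgroup, let $J'\subset I$ be finite, and let $g\in\Gamma\setminus D$.
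If $x\in\tilde{P}$ satisfies $yx=x\sigma_g(y)$ for all $y\in P^D\cap P_{I\setminus J'}$, then $x=0$.
In particular, $\sigma$ is an outer action.

\textup{(2)} We have $N_\beta'\cap\tilde{P}=P'\cap\tilde{P}$.
\end{lemm}
\begin{proof}
(1) By Lemma \ref{sites}, there is a sequence $i_n\to\infty$ in $I$ such that the points $di_n$, $d\in D\cup gD$, are distinct for each $n$.
Take a unitary $v\in R$ of trace zero and set $y_n:=\prod_{d\in D}\sigma_d(\pi_{i_n}(v))$.
For large $n$, this is a unitary of $P^D\cap P_{I\setminus J'}$.
The sequence $(y_n)$ is central in $\tilde{P}$, and $y_n^*\sigma_g(y_n)\to0$ weakly.
Hence $x=y_n^*x\sigma_g(y_n)\to0$ weakly.

(2) Let $\{m_j\}$ be a Pimsner--Popa basis of $P$ over $N_\beta$, and let $x\in N_\beta'\cap\tilde{P}$.
For $h\in H$, set $x_h:=\sum_jm_jx\sigma_h(m_j^*)$.
Expanding $ym_j$ in the basis, we get $yx_h=x_h\sigma_h(y)$ for $y\in P$.
By (1) with $D=\{e\}$, we have $x_h=0$ for $h\neq e$.
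Therefore
\[ |H|\,x=|H|\sum_jm_jxE_{N_\beta}(m_j^*)=\sum_{h\in H}x_h=x_e\in P'\cap\tilde{P}. \qedhere\]
\end{proof}

By Lemma \ref{commutant} and $H\cap L=\{e\}$, the inclusion $M_\beta\supset N_\beta$ is irreducible.
It is an inclusion of AFD factors of type $\mathrm{II}_1$ with index $|H||L|$.
Since $\sigma$ is an outer action of $\Gamma$, the standard invariant depends only on $(\Gamma,H,L)$ (See \cite{BH} and \cite{BDG}).
So it does not depend on $\beta$.

\begin{lemm}
\label{intermediate}
The space $L^2(P)$ is the sum of all irreducible $N_\beta$-subbimodules of $L^2(M_\beta)$ of dimension less than $|H|$.
\end{lemm}
\begin{proof}
We have $L^2(M_\beta)=\bigoplus_{l\in L}L^2(P)u_l$, and each summand has dimension $|H|$.
The summand $L^2(P)$ is reducible.
For $l\neq e$, the algebra of endomorphisms of $L^2(P)u_l$ is the relative commutant of $N_\beta$ in the basic extension of $P\supset\sigma_l(N_\beta)$, that is, $N_\beta'\cap(P\rtimes lHl^{-1})$.
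This is $\mathbf{C}$ by Lemma \ref{commutant} and Proposition \ref{group} (2).
\end{proof}

\section{Isomorphisms between the subfactors}
Let $\beta$ and $\gamma$ be actions of $\mathbf{F}_\infty$ on $R$.
Suppose that $k\in\Aut(R)$ satisfies $k\circ\beta_f=\gamma_f\circ k$ for all $f\in\mathbf{F}_\infty$.
Then $k^{\otimes I}$ conjugates $\sigma^\beta$ to $\sigma^\gamma$.
So it extends to an isomorphism $\kappa_k:M_\beta\to M_\gamma$ with $\kappa_k(u_l)=u_l$ and $\kappa_k(N_\beta)=N_\gamma$.
For a character $\chi$ of $L$, let $\hat{\sigma}_\chi$ be the automorphism of $M_\beta$ fixing $P$ pointwise and sending $u_l$ to $\chi(l)u_l$.

\begin{theo}
\label{rigid}
Let $p\in N_\gamma$ be a non-zero projection, and let $\theta:M_\beta\to pM_\gamma p$ be an isomorphism with $\theta(N_\beta)=pN_\gamma p$.
Then $p=1$ and
\[ \theta=\Ad u\circ\kappa_k\circ\hat{\sigma}_\chi.\]
Here $k\in\Aut(R)$ conjugates $\beta$ to $\gamma$, $\chi$ is a character of $L$, and $u\in P$ is a unitary with $\sigma^\gamma_h(u)\in\mathbf{T}u$ for $h\in H$.
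Moreover, $k$, $\chi$ and $\mathbf{T}u$ are uniquely determined.
\end{theo}

For the proof we fix $\theta$, and write $\sigma:=\sigma^\beta$ and $\sigma':=\sigma^\gamma$.
Cutting down by $p$ preserves the decomposition of a bimodule and the dimensions of its summands.
So Lemma \ref{intermediate} gives $\theta(P)=pPp$.

\begin{lemm}
\label{cocycle}
For each $g\in\Gamma$, there is a partial isometry $v_g\in P$, unique up to a scalar, such that $v_gv_g^*=p$, $v_g^*v_g=\sigma'_g(p)$ and
\[ \theta\circ\sigma_g\circ\theta^{-1}(x)=v_g\sigma'_g(x)v_g^*\qquad(x\in pPp).\]
We have $v_g\sigma'_g(v_{g'})\in\mathbf{T}v_{gg'}$, and we may take $v_h=p$ for $h\in H$.
\end{lemm}
\begin{proof}
The group $H$ acts outerly on $pPp$ by $\sigma'$, with fixed point algebra $pN_\gamma p$.
Hence there is $\delta_H\in\Aut(H)$ with $\theta\sigma_h\theta^{-1}=\sigma'_{\delta_H(h)}$ on $pPp$.
For $l\in L$, the unitary $\theta(u_l)$ of $pM_\gamma p$ normalizes $pPp$.
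By outerness, it has only one non-zero Fourier coefficient.
So $\theta(u_l)\in Pu_{\delta_L(l)}$ for some $\delta_L\in\Aut(L)$.

Set $\delta:=(\delta_H,\delta_L)\in\Delta$.
Composing these relations, we obtain for each $f\in F$ a partial isometry $v\in P$ with $vv^*=p$, $v^*v=\sigma'_{q(\delta(f))}(p)$ and
\[ \theta\circ\sigma_{q(f)}\circ\theta^{-1}(x)=v\sigma'_{q(\delta(f))}(x)v^*\qquad(x\in pPp).\]
For $f=w$ the left hand side is $x$.
Since $P$ is a factor, $\sigma'_{q(\delta(w))}$ is inner, and so $q(\delta(w))=e$.
By Proposition \ref{group} (3), we have $\delta=\id$.
This proves the existence of $v_g$.
The uniqueness holds because $pPp$ is a factor, and it implies the product relation.
\end{proof}

The next lemma is a form of Popa's cocycle rigidity \cite{P3}.
Its proof is short here because the perturbed action is already known to be weakly mixing.

\begin{lemm}
\label{untwist}
We have $p=1$, and there is a unitary $u\in P$ with $u^*v_g\sigma'_g(u)\in\mathbf{T}$ for all $g\in\Gamma$.
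\end{lemm}
\begin{proof}
Until the last paragraph, $g$ is in $\Gamma_1$, where $\sigma_g=\sigma'_g$.
Denote by $\tilde{\sigma}$ the diagonal action of $\Gamma_1$ on any tensor power of $P$.
All orbits of $\Gamma_1$ in $I$ are infinite, so $\tilde{\sigma}$ is ergodic by Lemma \ref{mixing}.
The action $\Ad(v_g\otimes1)\circ\tilde{\sigma}_g$ on $pPp\otimes P^{\otimes m}$ is conjugate to $\tilde{\sigma}$ by $\theta\otimes\id$.
Hence it is ergodic as well.

As an action of $\Gamma_1$, $\sigma$ is the permutation action on $M_2(\mathbf{C})^{\otimes(I_1\times\mathbf{N})}$.
Let $e\in M_2(\mathbf{C})\otimes M_2(\mathbf{C})$ be the projection onto the antisymmetric tensors.
The infinite tensor product of $\Ad\exp(\pi ite)$ is a flow $\alpha_t$ on $P\otimes P$.
It commutes with $\tilde{\sigma}$, and $\alpha_1$ is the flip.
The formula
\[ \xi\mapsto(v_g\otimes1)\tilde{\sigma}_g(\xi)\alpha_t(v_g\otimes1)^*\]
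defines a unitary representation of $\Gamma_1$ on $(p\otimes1)L^2(P\otimes P)\alpha_t(p\otimes1)$, because the scalars in Lemma \ref{cocycle} cancel.
As $t\to0$, the vector $(p\otimes1)\alpha_t(p\otimes1)$ becomes almost invariant.
By property (T), there is a non-zero invariant vector $\xi$ for some $t=1/n$.
By ergodicity, $\xi\xi^*$ is a multiple of $p\otimes1$.
After normalization, $\xi$ is therefore a partial isometry with $\xi\xi^*=p\otimes1$.
Comparing traces, we get $\xi^*\xi=\alpha_t(p\otimes1)$.
Then $a:=\xi\alpha_t(\xi)\cdots\alpha_{(n-1)t}(\xi)$ satisfies
\begin{equation}
\label{intertwiner}
aa^*=p\otimes1,\qquad a^*a=1\otimes p,\qquad(v_g\otimes1)\tilde{\sigma}_g(a)=a(1\otimes v_g).
\end{equation}

In leg notation, $a_{12}a_{23}a_{13}^*$ is a unitary of $pPp\otimes P\otimes P$.
By (\ref{intertwiner}), it is fixed by $\Ad(v_g\otimes1\otimes1)\circ\tilde{\sigma}_g$.
Hence $a_{13}\in\mathbf{T}a_{12}a_{23}$.
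For $x\in P$ it follows that
\[ a_{13}(x\otimes1\otimes1)a_{13}^*=a_{12}(x\otimes p\otimes1)a_{12}^*=a_{12}(x\otimes1\otimes1)a_{12}^*.\]
So $a(x\otimes1)a^*=\psi(x)\otimes1$ for some $\psi(x)\in P$.
We have $\psi(x^*)=\psi(x)^*$, $\psi(1)=p$ and $a(x\otimes1)=(\psi(x)\otimes1)a$.
Choose $\omega\in P_*$ with $u:=(\id\otimes\omega)(a)\neq0$.
Then $ux=\psi(x)u$ for all $x\in P$.
Hence $u^*u$ is central, and we may assume that $u$ is a unitary.
Taking $x=1$ gives $p=1$.
The unitary $(u^*\otimes1)a$ commutes with $P\otimes1$, so $a=u\otimes u'$ for a unitary $u'\in P$.
Now (\ref{intertwiner}) reads
\[ u^*v_g\sigma_g(u)\otimes\sigma_g(u')=1\otimes u'v_g.\]
Thus $u^*v_g\sigma_g(u)$ is a scalar for $g\in\Gamma_1$.

Set $\theta_0:=\Ad u^*\circ\theta$.
On $P$, it commutes with the action of $\Gamma_1$.
Let $g\in\Gamma_2$ and $c_g:=u^*v_g\sigma'_g(u)$.
Both $\theta_0\sigma_g\theta_0^{-1}=\Ad c_g\circ\sigma'_g$ and $\sigma'_g$ commute with the action of $\Gamma_1$.
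So does $\Ad c_g$, which means that $\mathbf{C}c_g$ is $\Gamma_1$-invariant.
By Lemma \ref{mixing}, $c_g$ is a scalar.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
By Lemma \ref{untwist}, we have $p=1$, and $\theta_0=\Ad u^*\circ\theta$ satisfies $\theta_0\sigma_g=\sigma'_g\theta_0$ on $P$ for all $g\in\Gamma$.
For $h\in H$ we also have $\theta\sigma_h=\sigma'_h\theta$.
Hence $\sigma'_h(u)\in\mathbf{T}u$.

The group $\langle a_1\rangle\times\langle a_2\rangle$ fixes $\pi_o(R)$ pointwise, under both actions.
By Lemmas \ref{mixing} and \ref{sites}, its fixed point algebra is exactly $\pi_o(R)$.
So $\theta_0\circ\pi_o=\pi_o\circ k$ for some $k\in\Aut(R)$.
On $\pi_o(R)$, the actions $\sigma$ and $\sigma'$ of $\mathbf{F}_\infty\subset\Gamma_2$ are $\beta$ and $\gamma$.
Hence $k$ conjugates $\beta$ to $\gamma$.
The translates of $\pi_o(R)$ generate $P$, so $\theta_0=\kappa_k$ on $P$.
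Since $P'\cap M_\beta=\mathbf{C}$, the automorphism $\kappa_k^{-1}\circ\theta_0$ is of the form $\hat{\sigma}_\chi$.

For the uniqueness, note that $(\pi_i(x))_{i\to\infty}$ is central in $P$ for $x\in R$.
Hence $k^{\otimes I}$ is inner only if $k=\id$.
So $\theta|_P$ determines $k$ and $\mathbf{T}u$, and then $\theta$ determines $\chi$.
\end{proof}

Let $K_\beta$ be the centralizer of $\beta(\mathbf{F}_\infty)$ in $\Aut(R)$.
It is a closed subgroup.

\begin{cor}
\label{out}
The inclusions $M_\beta\supset N_\beta$ and $M_\gamma\supset N_\gamma$ are isomorphic if and only if $\beta$ and $\gamma$ are conjugate.
The subgroup $\Int(M_\beta,N_\beta)$ is closed, and as topological groups
\[ \Out(M_\beta,N_\beta)\cong K_\beta\times\mathrm{Hom}(H,\mathbf{T})\times\mathrm{Hom}(L,\mathbf{T}).\]
If $H$ and $L$ are perfect, then $\Aut(M_\beta,N_\beta)=\Int(M_\beta,N_\beta)\rtimes_\kappa K_\beta$.
\end{cor}
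\begin{proof}
The first statement is immediate.
Let $\mathcal{N}$ be the closed group of unitary eigenvectors of $H$ in $P$.
It contains $\mathcal{U}(N_\beta)$ as an open subgroup, with quotient $\mathrm{Hom}(H,\mathbf{T})$.
The automorphisms $\kappa_k$ and $\hat{\sigma}_\chi$ commute, and act trivially on this quotient.
By Theorem \ref{rigid}, the natural map
\[ (\mathcal{N}/\mathbf{T})\rtimes\bigl(K_\beta\times\mathrm{Hom}(L,\mathbf{T})\bigr)\to\Aut(M_\beta,N_\beta)\]
is a continuous bijective homomorphism between Polish groups.
So it is a homeomorphism, and the remaining statements follow.
\end{proof}

\section{Locally compact groups as outer automorphism groups}
\subsection{Centralizers}
That every locally compact group is the centralizer of a probability measure preserving action of a countable group is due to Vaes \cite{V}.
We include a proof of the form we need.
For the facts on Poisson processes used in it, see Last--Penrose \cite[Chapters 12 and 18]{LP}.

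\begin{lemm}
\label{poisson}
Let $K$ be a locally compact group.
Then there are a non-atomic standard probability space $X$ and a countable group $\Lambda_0\subset\Aut(X)$ whose centralizer in $\Aut(X)$ is isomorphic to $K$ as a topological group.
\end{lemm}
\begin{proof}
Let $Y:=K\times\mathbf{R}$, with the product $\nu$ of a left Haar measure and the Lebesgue measure.
Let $\mathcal{G}$ be the group generated by the following $\nu$-preserving transformations.
First, $\id\times S$ for every measure preserving automorphism $S$ of $\mathbf{R}$.
Second, $(y,s)\mapsto(yg,c_gs)$ for $g\in K$, where $c_g>0$ is chosen so that $\nu$ is preserved.
The group $\mathcal{G}$ commutes with the left translations by $K$.

Let $X$ be the Poisson suspension of $(Y,\nu)$.
Then $L^2(X)$ is the symmetric Fock space over $L^2(Y)$, and $\mathcal{G}$ and $K$ act by second quantization.
Let $W:L^2(Y)\to L^2(X)$ be the embedding as the one-particle space.
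Its range generates the $\sigma$-algebra of $X$, and for real $f$ we have
\[ \int_Xe^{itW(f)}=\exp\int_Y(e^{itf}-1-itf)\,d\nu.\]
For a bounded interval $Z\subset\mathbf{R}$, let $e_Z$ be the projection onto the Fock space over $L^2(K\times Z)$, and let $e_0$ be the projection onto the constants.
The range of $e_Z$ is the space of vectors fixed by all $\id\times S$ such that $S$ fixes $Z$ pointwise.
Indeed, one such $S$ is conjugate on $\mathbf{R}\setminus Z$ to a non-trivial translation.

Let $\theta\in\Aut(X)$ commute with $\mathcal{G}$.
Then it commutes with each $e_Z$.
Divide $Z$ into $2^n$ equal intervals $Z_j$.
As $n\to\infty$, the projection $\sum_j(e_{Z_j}-e_0)$ converges strongly to the projection onto $W(L^2(K\times Z))$.
Hence $\theta\circ W=W\circ V$ for a unitary $V$ of $L^2(Y)$ preserving real functions.
The variables $W(f)$ and $W(Vf)$ have the same distribution.
By the uniqueness of the L\'evy measure, $f$ and $Vf$ have the same distribution on $\mathbf{R}\setminus\{0\}$.
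So $V$ and $V^{-1}$ send indicator functions to indicator functions.

The unitary $V$ commutes with multiplication by $1_{K\times Z}$ and with the translations of $\mathbf{R}$.
Hence $V=V_0\otimes1$, and $V_0$ comes from a measure preserving automorphism $T$ of $K$.
The second family of generators of $\mathcal{G}$ gives $T(yg)=T(y)g$ for almost all $(y,g)$.
Thus $T$ is a left translation, and so is $\theta$.

The left translations therefore give a continuous bijective homomorphism from $K$ onto the centralizer of $\mathcal{G}$ in $\Aut(X)$.
Both groups are Polish, so it is a homeomorphism.
Let $\Lambda_0$ be a countable dense subgroup of the image of $\mathcal{G}$ in $\Aut(X)$.
\end{proof}

\begin{prop}
\label{base}
Let $K$ be a locally compact group.
Then there is an action $\beta$ of $\mathbf{F}_\infty$ on $R$ such that $K_\beta\cong K$ as topological groups, and $K_\beta$ fixes pointwise a tensor factor $R_0\cong R$ of $R$.
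\end{prop}
\begin{proof}
Take $X$ and $\Lambda_0$ as in Lemma \ref{poisson}.
For $J\subset\mathbf{N}$, let $\Alt(J)$ be the group of finitely supported even permutations of $J$.
The locally finite group $\Alt(\mathbf{N})$ acts freely on $X^{\mathbf{N}}$, and ergodically by Lemma \ref{mixing}.
So we may identify
\[ R=L^\infty(X^{\mathbf{N}})\rtimes\Alt(\mathbf{N}).\]
The diagonal action embeds $\Aut(X)$ in $\Aut(R)$ as a topological group.
Let $\beta$ map $\mathbf{F}_\infty$ onto the countable group generated by $\Lambda_0$ and all $\Ad u_s$, $s\in\Alt(\mathbf{N})$.

Clearly $K\subset K_\beta$.
Conversely, let $k\in K_\beta$.
Then $k(u_s)\in\mathbf{T}u_s$, and $k(u_s)=u_s$ because $\Alt(\mathbf{N})$ is perfect.
Every non-trivial permutation in $\Alt(\mathbf{N})$ has an infinite orbit under conjugation by $\Alt(\mathbf{N}\setminus\{1\})$.
Together with Lemma \ref{mixing}, this shows that the relative commutant of $\Alt(\mathbf{N}\setminus\{1\})$ in $R$ is the first copy of $L^\infty(X)$.
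So $k$ restricts to an automorphism of this copy which commutes with $\Lambda_0$, that is, to an element of $K$.
This copy and the unitaries $u_s$ generate $R$.
Hence $k\in K$.

Finally, take disjoint infinite sets $J_n\subset\mathbf{N}$, and a unital copy of $M_2(\mathbf{C})$ in the group factor of each $\Alt(J_n)$.
These copies commute with each other and are fixed by $K$.
Moreover, each $L^\infty(X^m)\rtimes\Alt(\{1,\dots,m\})$ commutes with all but finitely many of them.
So they generate a copy $R_0$ of $R$ such that $R=R_0\otimes(R_0'\cap R)$.
\end{proof}

\subsection{The realization theorem}
For indices other than $3600$ we use the following result, and only there.

\begin{theo}
\textup{(Bisch--Nicoara \cite{BN})}
\label{Ainfty}
For every real number $t\geq20$, the factor $R$ has an irreducible subfactor with index $t$ and principal graph $A_\infty$.
\end{theo}

\begin{theo}
\label{main}
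Let $K$ be a locally compact group, and let $\lambda=3600$ or $\lambda\in[72000,\infty)$.
Then there are an irreducible inclusion $M\supset N$ of AFD factors of type $\mathrm{II}_1$ with index $\lambda$ and an action $\kappa$ of $K$ on it with the following properties.

\textup{(1)} We have $\Aut(M,N)=\Int(M,N)\rtimes_\kappa K$ as topological groups.
In particular, $\Out(M,N)\cong K$.

\textup{(2)} If $p\in N$ is a projection and $pMp\supset pNp$ is isomorphic to $M\supset N$, then $p=1$.

\textup{(3)} The algebra $N^K$ contains a unital copy of $R$.

For $\lambda=3600$, the standard invariant can be taken independent of $K$.
\end{theo}
\begin{proof}
Let $H$ and $L$ be copies of the alternating group of order $60$, and take $\beta$ and $R_0$ from Proposition \ref{base}.
We identify $K$ with $K_\beta$.

By Lemma \ref{sites}, there is $i\in I$ such that the points $lhi$, $l\in L$, $h\in H$, are distinct.
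Set $O:=Hi$.
The algebras $\sigma_h(\pi_i(R_0))$, $h\in H$, generate a tensor factor of $P_O$.
It is fixed pointwise by $K$, and $H$ acts on it outerly by permuting the components.
By the uniqueness of outer actions of finite groups on $R$ (Jones \cite{J}), this action is conjugate to its tensor product with $\id_R$.
Hence we obtain a decomposition
\[ P=A\otimes B,\qquad R\cong B\subset P_O,\]
in which both $H$ and $K$ fix $B$ pointwise.
Then $H$ acts outerly on $A$, and $N_\beta=A^H\otimes B$.

\textbf{Case 1.} Let $\lambda=3600$.
Take $M:=M_\beta$ and $N:=N_\beta$.
Property (1) is Corollary \ref{out}, property (2) follows from Theorem \ref{rigid}, and $B\subset N^K$.

\textbf{Case 2.} Let $\lambda=3600t$ with $t\geq20$.
Take $Q\subset B$ of index $t$ as in Theorem \ref{Ainfty}, and set
\[ M:=M_\beta,\qquad N:=A^H\otimes Q.\]
The index is $\lambda$, the action $\kappa$ preserves $N$, and $Q\subset N^K$.

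We claim that $L^2(P)u_l$ is an irreducible $N$-bimodule for $l\in L\setminus\{e\}$.
Let $B_1$ be the basic extension of $\sigma_l(B)\supset\sigma_l(Q)$, and set $\tilde{P}:=\sigma_l(A)\otimes B_1$.
This algebra has the form required in Lemma \ref{commutant}, with $J=lO$.
Since $Q$ is irreducible in $B$, we have $P'\cap\tilde{P}=\mathbf{C}$.
The basic extension of $P\supset\sigma_l(N)$ is $\tilde{P}\rtimes lHl^{-1}$, where the group acts trivially on $B_1$.
So we have to show that an element $x=\sum_gx_gu_g$ of this algebra which commutes with $N$ is a scalar.

We have $yx_g=x_g\sigma_g(y)$ for $y\in N$, and $N\supset P^H\cap P_{I\setminus O}$.
By Lemma \ref{commutant} (1) and $H\cap lHl^{-1}=\{e\}$, we get $x\in\tilde{P}$.
Since $O\cap lO=\emptyset$, the algebra $B$ is a tensor factor of $\tilde{P}$, and hence $Q'\cap\tilde{P}=B'\cap\tilde{P}$.
Thus $x$ commutes with $N\vee B=N_\beta$.
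By Lemma \ref{commutant} (2), $x$ is a scalar.
This proves the claim.

The $Q$-bimodule $L^2(B)$ is the sum of $L^2(Q)$ and an irreducible bimodule of dimension $t-1$.
The $A^H$-bimodule $L^2(A)$ is the sum of $L^2(A^H)$ and irreducible bimodules of dimensions $3$, $4$ and $5$.
Therefore, as $N$-bimodules, $L^2(N_\beta)$ is the sum of two irreducible bimodules of dimensions $1$ and $t-1$, while every irreducible summand of $L^2(M)\ominus L^2(N_\beta)$ has one of the dimensions
\[ 3,\quad4,\quad5,\quad3(t-1),\quad4(t-1),\quad5(t-1),\quad60t.\]
None of these equals $1$ or $t-1$.
In particular, $L^2(N)$ is the only subbimodule of $L^2(M)$ of dimension $1$.
So every unitary of $M$ normalizing $N$ belongs to $N$, and $N'\cap M=\mathbf{C}$.

Let $p\in N$, and let $\theta$ be an isomorphism of $M\supset N$ onto $pMp\supset pNp$.
The list of dimensions shows that $\theta(N_\beta)=pN_\beta p$.
By Theorem \ref{rigid}, $p=1$ and $\theta=\Ad u\circ\kappa_k$ with $u\in\mathcal{U}(N_\beta)$ and $k\in K$.
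Since $\theta$ and $\kappa_k$ preserve $N$, the unitary $u$ normalizes $N$, and so $u\in N$.
This proves (2) and shows that $\Aut(M,N)$ is the subgroup $\Int(M,N)\rtimes_\kappa K$ of $\Aut(M,N_\beta)$.
Hence (1) follows from Case 1.
\end{proof}

\begin{cor}
\textup{(1)} For every $\lambda$ as in Theorem \ref{main}, there is an irreducible inclusion of AFD factors of type $\mathrm{II}_1$ with index $\lambda$ all of whose automorphisms are inner.

\textup{(2)} There is a standard invariant of index $6$ such that, for every locally compact group $K$, some irreducible inclusion of AFD factors of type $\mathrm{II}_1$ with this invariant satisfies $\Out(M,N)\cong K\times\mathbf{Z}/6\mathbf{Z}$.
\end{cor}
\begin{proof}
For (1), take $K=\{e\}$.
For (2), apply Corollary \ref{out} and Proposition \ref{base} with $H=\mathbf{Z}/2\mathbf{Z}$ and $L=\mathbf{Z}/3\mathbf{Z}$.
\end{proof}

\section{Classification of actions}
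\subsection{Classification up to stable conjugacy}
Let $M\supset N$ and $\kappa$ be as in Theorem \ref{main}, and let $\alpha$ be an action of a locally compact group $G$ on $M\supset N$.
By Theorem \ref{main} (1), there are a unique continuous homomorphism $\varphi_\alpha:G\to K$ and a Borel map $v:G\to\mathcal{U}(N)$ such that
\[ \alpha_g=\Ad v_g\circ\kappa_{\varphi_\alpha(g)}.\]
We have $v_g\kappa_{\varphi_\alpha(g)}(v_h)=\mu(g,h)v_{gh}$ for a Borel $2$-cocycle $\mu$ with values in $\mathbf{T}$.
Its class $\mu_\alpha\in H^2(G,\mathbf{T})$ does not depend on the choice of $v$.
The action $\alpha$ is outer if and only if $\varphi_\alpha$ is injective.

\begin{theo}
\label{classify}
For two actions $\alpha$ and $\alpha'$ of a locally compact group $G$ on $M\supset N$, the following are equivalent.

\textup{(a)} They are cocycle conjugate.

\textup{(b)} They are stably conjugate.

\textup{(c)} We have $\mu_\alpha=\mu_{\alpha'}$, and $\varphi_{\alpha'}=k\varphi_\alpha(\cdot)k^{-1}$ for some $k\in K$.

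Every continuous homomorphism $G\to K$ occurs together with the trivial class.
If $G$ is compact, or discrete and amenable, it occurs together with every class in $H^2(G,\mathbf{T})$.
\end{theo}
\begin{proof}
Write $\varphi,v,\mu$ and $\varphi',v',\mu'$ for the data of $\alpha$ and $\alpha'$.
The implication (a) $\Rightarrow$ (b) holds in general.

(b) $\Rightarrow$ (c).
Let $\Theta$ be an automorphism of $(M\supset N)\otimes B(L^2G)$.
If $\Theta$ or $\Theta^{-1}$ scaled the trace by a number less than $1$, then $M\supset N$ would be isomorphic to a proper corner of itself.
This contradicts Theorem \ref{main} (2).
So $\Theta$ preserves the trace, and after perturbation by a unitary of $N\otimes B(L^2G)$ it fixes $1\otimes B(L^2G)$ pointwise.
By Theorem \ref{main} (1), we get $\Theta=\Ad U\circ(\kappa_k\otimes\id)$ with $k\in K$ and a unitary $U\in N\otimes B(L^2G)$.

Suppose that $\Theta$ conjugates $\alpha\otimes\Ad\rho$ to $\alpha'\otimes\Ad\rho$.
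Comparing the two actions modulo inner automorphisms, we get $\varphi'=k\varphi(\cdot)k^{-1}$.
Then
\[ U(\kappa_k(v_g)\otimes\rho_g)(\kappa_{\varphi'(g)}\otimes\id)(U^*)=c(g)\,v'_g\otimes\rho_g\]
for a Borel function $c:G\to\mathbf{T}$.
With respect to the action $\kappa_{\varphi'(g)}\otimes\id$, the left hand side has $2$-cocycle $\mu$.
The right hand side has $2$-cocycle $c(g)c(h)c(gh)^{-1}\mu'(g,h)$.
Hence $\mu_\alpha=\mu_{\alpha'}$.

(c) $\Rightarrow$ (a).
After conjugating $\alpha$ by $\kappa_k$ and multiplying $v$ by a scalar function, we may assume that $\varphi=\varphi'$ and $\mu=\mu'$.
Then $u_g:=v'_gv_g^*$ satisfies $\alpha'_g=\Ad u_g\circ\alpha_g$ and
\[ u_g\alpha_g(u_h)=v'_g\kappa_{\varphi(g)}(v'_h)\bigl(v_g\kappa_{\varphi(g)}(v_h)\bigr)^*=u_{gh}.\]
So $u$ is a Borel $\alpha$-cocycle in $N$, and it is automatically continuous.

For the last statements, let $\varphi:G\to K$ be given, and let $v$ be a Borel projective representation of $G$ in $\mathcal{U}(R)$.
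By Theorem \ref{main} (3), we may regard $v$ as taking values in $N^K$.
Then $\Ad v_g\circ\kappa_{\varphi(g)}$ is an action whose invariants are $\varphi$ and the class of $v$.
If $G$ is compact, every class comes from a finite dimensional projective representation.
If $G$ is discrete and amenable, its twisted group von Neumann algebras are finite and injective, so they embed in $R$.
\end{proof}

\subsection{Actions of $\mathbf{T}$ and of $\mathbf{Z}/2\mathbf{Z}$}
Since $H^2(\mathbf{T},\mathbf{T})$ is trivial, the stable conjugacy classes of actions of $\mathbf{T}$ correspond bijectively to the conjugacy classes of continuous homomorphisms $\mathbf{T}\to K$.
There is exactly one class if $K$ is totally disconnected.
The classes are indexed by $\mathbf{Z}^n$ if $K=\mathbf{T}^n$, and by the non-negative integers if $K=SU(2)$.
All of this happens with one standard invariant.

For finite groups, the set of classes can even fail to be countably separated.

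\begin{cor}
For every $\lambda$ as in Theorem \ref{main}, there are an irreducible inclusion of AFD factors of type $\mathrm{II}_1$ with index $\lambda$ and a continuous family $\{\alpha^x\}_{x\in\{0,1\}^{\mathbf{N}}}$ of outer actions of $\mathbf{Z}/2\mathbf{Z}$ on it with the following property.
The actions $\alpha^x$ and $\alpha^y$ are stably conjugate if and only if $x_n=y_n$ for all but finitely many $n$.
\end{cor}
\begin{proof}
Let $A$ be the group of sequences in $\mathbf{Z}/4\mathbf{Z}$ having only finitely many terms outside $2\mathbf{Z}/4\mathbf{Z}$.
It is locally compact, with compact open subgroup $A_0:=(2\mathbf{Z}/4\mathbf{Z})^{\mathbf{N}}\cong\{0,1\}^{\mathbf{N}}$.
Set $K:=A\rtimes\{\pm1\}$.
For $x\in A_0$, let $\alpha^x$ be generated by the involution $\kappa_{(x,-1)}$.
The elements $(x,-1)$ and $(y,-1)$ are conjugate in $K$ if and only if $x-y\in2A$, and $2A$ consists of the finitely supported elements of $A_0$.
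Now apply Theorem \ref{classify}.
\end{proof}

\begin{rema}
The proof of the equivalence of (a), (b) and (c) uses only properties (1) and (2) of Theorem \ref{main}.
So it applies to $M_\beta\supset N_\beta$ for every $\beta$, when $H$ and $L$ are perfect.
If $\beta$ is trivial, then $K_\beta=\Aut(R)$.
On this inclusion, the actions $\kappa\circ\varphi$ and $\kappa\circ\varphi'$ are cocycle conjugate exactly when the actions $\varphi$ and $\varphi'$ on $R$ are conjugate.
\end{rema}

\end{document}
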